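\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\title{Hyperbolic Chalker-Coddington networks\\ and their metallic phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\HM}{{\mathbb H}}
\newcommand{\UM}{{\mathbb U}}
\newcommand{\DM}{{\mathbb D}}
\newcommand{\SM}{{\mathbb S}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Bb}{{\cal B}}
\newcommand{\one}{{\bf 1}}
\newcommand{\blk}{\one_{\rm black}}
\newcommand{\Far}{{\rm Far}}
\newcommand{\cro}{{\rm cr}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\geo}{{\mathfrak g}}

\begin{document}

\maketitle

\begin{abstract}
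A Chalker-Coddington network is a chessboard of scattering events joined by channels with uniformly distributed random phases. It models the transition between two quantum Hall plateaux. On every periodic chessboard in the hyperbolic plane, and for any number of channels, the plateaux are shown to be separated by an open set of parameters on which the spectrum is almost surely purely absolutely continuous. No small parameter is involved. The proof constructs a Hall number which is H\"older continuous in the scattering matrix, but equals a Fredholm index whenever the spectrum is singular.
\end{abstract}

\section{Hyperbolic networks}

A Chalker-Coddington network places a scattering event at each vertex of a chessboard. Here the chessboard is an edge-to-edge tiling of the hyperbolic plane $\HM$, of curvature $-1$, by compact simple polygons with geodesic sides. Four tiles meet at each vertex, and they are alternately black and white. The coloured tiling is supposed to be invariant under a discrete group $\Gamma$ of orientation preserving isometries acting freely with compact quotient. Each edge is oriented so that its black tile is on the left, and it carries $L$ channels. The set of channels is $\Ee$, and $x\in\Ee$ runs from the vertex $x^-$ to the vertex $x^+$.

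At each vertex the two incoming edges are numbered $1,2$ in a $\Gamma$-invariant way. The outgoing edge $j$ is the one which continues the incoming edge $j$ along its black tile. Given
$$
S\;=\;\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}\;\in\;{\rm U}(2L)\;,
$$
let $\SM$ be the unitary on $\ell^2(\Ee)$ which at every vertex maps the incoming to the outgoing amplitudes by $S$. The network operator is
$$
\UM\;=\;\DM\,\SM\;,\qquad \DM\;=\;{\rm diag}(\omega_x)_{x\in\Ee}\;,
$$
with independent phases $\omega_x$ uniformly distributed on the unit circle. For $\beta=0$ all waves circle the black tiles, and for $\alpha=0$ they circle the white ones. These are the centres of the two plateaux. We call $S$ {\it generic} if none of its entries vanishes.

Let $D\subset\HM$ and $F\subset\Ee$ be fundamental domains for $\Gamma$. Then $\kappa=|D|/|F|$ is the total curvature per channel, in absolute value. Examples are obtained by joining the midpoints of consecutive edges in a regular tiling $\{p,q\}$ with $\frac1p+\frac1q<\frac12$. One may also first cut each square of $\{4,5\}$ into $n^2$ quadrilaterals. The resulting network is the usual square one, apart from isolated defects which are of order $n$ steps apart, and $\kappa$ is of order $n^{-2}$.

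\vspace{.2cm}

We prove that on every such chessboard the plateau transition passes through a metal. The results are the following.

\begin{itemize}

\item For generic $S$, the spectrum of $\UM$ is either almost surely singular or almost surely purely absolutely continuous (Theorem~\ref{theo-dichotomy}). It is pure point if $\beta$ or $\alpha$ is small (Proposition~\ref{prop-loc}).

\item There is a real Hall number $\sigma(S)$, equal to $0$ and $L$ on the two plateaux, which satisfies $|\sigma(S)-\sigma(S')|\leq 400\,\kappa^{-1}\|S-S'\|^{1/2}$ (Theorems~\ref{theo-Hoelder} and \ref{theo-metal}).

\item If $S$ is generic and the spectrum is singular, then $\sigma(S)$ is an integer, namely the edge index along a slit (Theorem~\ref{theo-quant}).

\item Hence every path of generic matrices from one plateau to the other contains open intervals on which the spectrum is almost surely purely absolutely continuous (Theorem~\ref{theo-metal}). For $L=1$ there is such an interval of length at least of order $\kappa^2$. On the regular chessboards it contains the self-dual point (Corollary~\ref{coro-scalar}).

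\end{itemize}

Let us place this in the literature. The Euclidean network with $L=1$ was introduced in \cite{CC}. Marin and Schulz-Baldes \cite{MS} developed the spectral theory of chains of ${\rm U}(2L)$ scattering events, the scattering zippers, which include the network on a strip. In such geometries randomness localizes \cite{ABJ1,BM,KB}, and so it does in the plane near the plateau centres \cite{ABJ2}. That a change of the Hall conductance requires extended states was argued by Halperin \cite{Hal}. The rigorous versions in \cite{BES,GKS} give a diverging localization length and non-trivial transport, but no continuous spectrum. Absolutely continuous spectrum is known for networks with an interface between the two plateaux \cite{ABJ3}. For homogeneous disorder it is known on trees \cite{Kle,AW,HJ}, and recently for Anderson models on the hyperbolic square lattice \cite{BO} and at weak disorder on $\ZM^d$, $d\geq3$ \cite{OA1}. We are not aware of an earlier proof of extended bulk states at a plateau transition. Here they are forced by topology, at fully random phases and for arbitrarily small $\kappa$. The Euclidean network is expected to have a single critical point instead, and that conjecture is not settled here.

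Several ingredients have precedents. The hyperbolic area cocycle describes the Hall conductance in \cite{CHMM}, and the mean enclosed area is the quantized magnetization of \cite{NRLBR} in localized driven systems. The classical counterpart of our result is the intermediate phase of percolation in the hyperbolic plane \cite{BS}, and Proposition~\ref{prop-twopoint} is modelled on a lemma of Schramm, see \cite{Koz}. Lemma~\ref{lem-close} expresses that a channel with a random phase acts on average like B\"uttiker's probe \cite{Bue}. Closing a thinning family of ports in this way is used in \cite{OA2} for the planar Anderson model, where time reversal symmetry gives an energy inequality. That symmetry is absent here, and we follow a winding number instead.

Constants $C$ depend only on the tiling and on $L$. The facts from hyperbolic geometry that we use are collected in Appendix~A.

\section{Preliminaries on open channels}
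\label{sec-prel}

A channel is opened by cutting it and attaching leads to both ends. Let $O\subset\Ee$ be the set of open channels, $Q$ the projection onto the closed ones, and $(e_a)_{a\in\Ee}$ the standard basis. A wave injected through $a\in O$ evolves as $\phi_n=\SM(Q\DM\SM)^ne_a$, $n\geq0$. It leaves the network on reaching an open channel:
\begin{equation}
\label{eq-loss}
\|\phi_{n+1}\|^2\;=\;\|\phi_n\|^2-\sum_{b\in O}|\phi_n(b)|^2\;.
\end{equation}
The transposed matrices $\SM^T(Q\DM\SM^T)^n$ describe the network with all channels reversed. So every statement on outgoing waves has a counterpart for incoming ones, obtained {\it by reversal}. For instance, \eqref{eq-loss} gives $\sum_{a\in O}\sum_n|\phi_n(f)|^2\leq1$ for each $f\in\Ee$.

As $\phi_n(f)$ is a homogeneous polynomial of degree $n$ in the phases, these random variables are orthogonal. Hence one can define, with convergence in $L^2$,
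\begin{equation}
\label{eq-J}
\psi^O(f,a)\;=\;\sum_{n\geq0}\phi_n(f)\;,\qquad
J^O(a,f)\;=\;\EE\,|\psi^O(f,a)|^2\;,\qquad
\sum_{a\in O}J^O(a,f)\;\leq\;1\;.
\end{equation}
Almost surely, $\psi^O(f,a)$ is also the radial limit at $\zeta=1$ of the $H^2$ function $\sum_n\zeta^n\phi_n(f)$, which arises on replacing $\DM$ by $\zeta\DM$. It does not involve the phases of the open channels. The $O\times O$ block of $\psi^O$ is the {\it scattering matrix} of $O$. It is a contraction by \eqref{eq-loss}.

Let $c_k(a,f)$ be the sum of the $\SM$-amplitudes of all paths from $a$ to $f$ which pass $k_x$ times through each channel $x$ in between. It does not depend on $O$, and
\begin{equation}
\label{eq-paths}
J^O(a,f)\;=\;\sum_{k\,:\;\supp\, k\,\cap\, O=\emptyset}|c_k(a,f)|^2\;.
\end{equation}
Therefore {\it $J^O(a,f)$ decreases when channels are opened, and it is continuous under monotone limits of $O$}. The mean survival probability $\EE\|\phi_n\|^2$ decreases for the same reason.

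The intensity $j(f)=|\psi^O(f,a)|^2$ is conserved at each vertex, because $S$ is unitary. If $j$ is summable, this gives for every bounded function $g$ on the vertices
\begin{equation}
\label{eq-flux}
\sum_{f\notin O}j(f)\,\bigl(g(f^+)-g(f^-)\bigr)\;=\;\sum_{b\in O}j(b)\,g(b^-)\;-\;g(a^+)\;.
\end{equation}

The resolvent of a zipper is a M\"obius transform of its boundary condition \cite{MS}. We need this for one channel at a time.

\begin{lemma}
\label{lem-close}
Let $x\in O$, $O'=O\setminus\{x\}$ and $s=\psi^O(x,x)$. For $a\in O'$ and $f\in\Ee$,
\begin{equation}
\label{eq-Moebius}
\psi^{O'}(f,a)\;=\;\psi^O(f,a)+\psi^O(f,x)\,\frac{\omega_x}{1-\omega_xs}\,\psi^O(x,a)\;,
\end{equation}
and
$$
J^{O'}(a,f)\;=\;J^O(a,f)+\Lambda_x^O(a,f)\;,\qquad
\Lambda^O_x(a,f)\;=\;\EE\,\frac{|\psi^O(x,a)|^2\,|\psi^O(f,x)|^2}{1-|s|^2}\;,
$$
where the fraction is set to $0$ if $|s|=1$. Moreover,
\begin{equation}
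\label{eq-marginals}
\sum_{a\in O'}\Lambda^O_x(a,f)\;\leq\;J^O(x,f)\;,\qquad
\sum_{b\in O'}\Lambda^O_x(a,b)\;\leq\;J^O(a,x)\;.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} For $|\zeta|<1$, sort the paths by their number of passages through $x$ and sum the geometric series. Radial limits give \eqref{eq-Moebius}. If $|s|<1$, then $\omega_x(1-\omega_xs)^{-1}$ has mean $0$ and mean square modulus $(1-|s|^2)^{-1}$ over $\omega_x$. The remaining claims follow because the scattering matrix is a contraction. Namely, $\sum_{a\in O'}|\psi^O(x,a)|^2$ and $\sum_{b\in O'}|\psi^O(b,x)|^2$ are at most $1-|s|^2$. \hfill$\Box$

\begin{lemma}
\label{lem-generic}
Let $S$ be generic, $a\in O$ and $O\neq\{a\}$. Then there is $b\in O\setminus\{a\}$ with $\psi^O(b,a)\neq0$ almost surely. In particular, $|\psi^O(a,a)|<1$ almost surely.
\end{lemma}

\noindent{\bf Proof.} Tile boundaries are directed cycles, so any two channels are joined by a directed path. Take $b\in O\setminus\{a\}$ closest to $a$. Different shortest paths from $a$ to $b$ give different monomials with non-zero coefficients. Hence some $\phi_n(b)$ is a non-zero polynomial, and almost surely $\sum_n\zeta^n\phi_n(b)$ is a non-trivial $H^2$ function. Its boundary values vanish almost nowhere, and their law is rotation invariant. \hfill$\Box$

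\vspace{.2cm}

Let $O_\eta$ contain each channel independently with probability $\eta\in(0,1]$, independently of the phases, and set $O_\eta^x=O_\eta\cup\{x\}$. Expectations also include $O_\eta$ from now on, while $J^O$ and $\Lambda^O_x$ remain functions of $O$. We use the mass transport identities
$$
\sum_{x\in F}\sum_{y\in\Ee}g(x,y)=\sum_{y\in F}\sum_{x\in\Ee}g(x,y)\;,\qquad
\int_Ddz\sum_{x\in\Ee}g(x,z)=\sum_{x\in F}\int_\HM dz\;g(x,z)\;,
$$
valid for non-negative $\Gamma$-invariant functions $g$.

\begin{lemma}
\label{lem-dwell}
One has
\begin{equation}
\label{eq-dwell}
\sum_{x\in F}\;\EE\sum_{f\in\Ee}J^{O_\eta^x}(x,f)\;\leq\;\frac{|F|}{\eta}\;.
\end{equation}
For almost every $O_\eta$ and every $O\supset O_\eta$, the sums $\sum_fJ^O(a,f)$, $a\in O$, are finite and the scattering matrix of $O$ is almost surely unitary. If $S$ is generic, then the first inequality in \eqref{eq-marginals} is an equality for such $O$, and $\sum_{a\in O}J^O(a,f)=1$ for $f\notin O$.
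\end{lemma}

\noindent{\bf Proof.} As $\eta\,\EE J^{O_\eta^x}(x,f)=\EE\,\one_{x\in O_\eta}J^{O_\eta}(x,f)$, mass transport and \eqref{eq-J} give \eqref{eq-dwell}. By monotonicity, $\sum_n\EE\|\phi_n\|^2=\sum_fJ^O(a,f)$ is then finite for $O\supset O_\eta$. By \eqref{eq-loss}, the columns of the scattering matrix are unit vectors. So are the rows, by reversal, and a contraction with these properties is unitary. For generic $S$ one has $|s|<1$ by Lemma~\ref{lem-generic}, which gives equality in \eqref{eq-marginals}. Finally, close $f$ in $O\cup\{f\}$. With $s=\psi^{O\cup\{f\}}(f,f)$, Lemma~\ref{lem-close} gives $\sum_{a\in O}J^O(a,f)=(1-\EE|s|^2)+\EE|s|^2$. \hfill$\Box$

\section{Return amplitudes and spectral type}

Let $s_x=\psi^{\{x\}}(x,x)$. Then $1-|s_x|^2$ is the probability that a wave sent into $x$ escapes to infinity.

\begin{theo}
\label{theo-dichotomy}
For generic $S$, exactly one of the following holds.

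\vspace{.1cm}

\noindent{\rm (i)} Almost surely $|s_x|=1$ for all $x$, and the spectrum of $\UM$ is singular. In this case the scattering matrix of every set $O$ is almost surely unitary.

\vspace{.1cm}

\noindent{\rm (ii)} Almost surely $|s_x|<1$ for all $x$, and the spectrum of $\UM$ is purely absolutely continuous and equal to the unit circle.
\end{theo}

\noindent{\bf Proof.} Let $s=(s_{ab})$ be the scattering matrix of $\{x,y\}$. By Lemma~\ref{lem-generic}, $s_{yx}\neq0$ and $|s_{yy}|<1$ almost surely. Set $c=\omega_ys_{yx}(1-\omega_ys_{yy})^{-1}$. By \eqref{eq-Moebius}, $s$ maps $\binom1c$ to $\binom{s_x}{c/\omega_y}$, so that
$$
1-|s_x|^2\;=\;\binom1c^{\!*}(\one-s^*s)\binom1c\;.
$$
As $c$ is an injective function of $\omega_y$, the right hand side is positive for almost every $\omega_y$ unless $s$ is unitary. Up to null sets, the event $\{|s_x|<1\}$ therefore equals $\{s\mbox{ is not unitary}\}$, and by symmetry it equals $\{|s_y|<1\}$. It is thus $\Gamma$-invariant, and has probability $0$ or $1$.

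Write $s_x(\zeta)=\sum_n\zeta^n\phi_n(x)$ for $O=\{x\}$. Then $e_x^*(\one-\zeta\UM)^{-1}e_x=(1-\zeta\omega_xs_x(\zeta))^{-1}$. The spectral measure of $e_x$ therefore has the absolutely continuous density
$$
\frac{1-|s_x(\zeta)|^2}{|1-\zeta\omega_xs_x(\zeta)|^2}
$$
at the point $\overline\zeta$ of the circle. The mean of this over $\omega_x$ is $1$ if $|s_x(\zeta)|<1$, and $0$ otherwise. As $s_x(\zeta)$ has the law of $s_x$, the expected absolutely continuous mass is the probability of $\{|s_x|<1\}$. If this is $1$, the density is also positive almost everywhere. The spectral claims follow.

In case (i), $\EE\|\phi_n\|^2\to0$ for $O=\{a\}$, hence for all $O\ni a$ by monotonicity. Unitarity follows as in Lemma~\ref{lem-dwell}. \hfill$\Box$

\vspace{.2cm}

We refer to (i) as the {\it singular case}. It occurs near the plateau centres, by the argument of Aizenman and Molchanov \cite{AM}, compare \cite{ABJ2}.

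\begin{proposi}
\label{prop-loc}
There is $\epsilon_0\in(0,1)$ such that $\UM$ almost surely has pure point spectrum if $\|\beta\|<\epsilon_0$ or $\|\alpha\|<\epsilon_0$.
\end{proposi}

\noindent{\bf Proof.} Let $\|\beta\|=\|\gamma\|<\epsilon_0$, and group the channels by their black tiles. In the other case one uses the white tiles. For $|\zeta|<1$ and a set $\Bb$ of tiles, let $G^\Bb$ be the inverse of the restriction of $\DM^{-1}-\zeta\SM$ to $\Bb$. For $B\in\Bb$, Schur's formula gives $G^\Bb_{BB}=(\one-\DM_BM)^{-1}\DM_B$ with a strict contraction $M$ not depending on the phases $\DM_B$ on $B$. The function $u\mapsto(\one-u\DM_BM)^{-1}$ has positive real part on the unit disc. Kolmogorov's inequality, applied to a common rotation of these phases, bounds the mean of $\|G^\Bb_{BB}\|^{1/2}$ over $\DM_B$ by $C$. For $B'\neq B$,
$$
G^\Bb_{BB'}\;=\;\zeta\,G^\Bb_{BB}\sum_{B''\neq B}\SM_{BB''}\,G^{\Bb\setminus\{B\}}_{B''B'}\;.
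$$
The sum has at most $C$ terms, does not depend on $\DM_B$, and $\|\SM_{BB''}\|\leq C\epsilon_0$. Iteration gives $\EE\|G^\Bb_{BB'}\|^{1/2}\leq C(C\epsilon_0^{1/2})^n$ for tiles $n$ steps apart. For small $\epsilon_0$ this is summable, so $\EE\|(\one-\zeta\UM)^{-1}e_x\|^{1/2}$ is bounded uniformly in $\zeta$. By Fatou's lemma, $\|(\one-\zeta\UM)^{-1}e_x\|$ almost surely stays bounded along almost every radius. By the Simon-Wolff criterion for unitaries \cite{SW,Com}, this implies that the spectral measure of $e_x$ is pure point for almost every $\omega_x$. \hfill$\Box$

\vspace{.2cm}

No decay rate is assumed in the singular case. Nevertheless curvature forces one on the conductance between two channels $x\neq y$,
$$
\tau(x,y)\;=\;J^{\{x,y\}}(x,y)\;.
$$
Note that $\tau$ is symmetric in the singular case, because the $2\times2$ scattering matrix is unitary. We write $d(x,y)$ for the distance between $x^+$ and $y^+$.

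\begin{proposi}
\label{prop-twopoint}
In the singular case, $\;\sum_{x\in F}\sum_{y\neq x}e^{-\frac34d(x,y)}\,\tau(x,y)\leq C$.
\end{proposi}

\noindent{\bf Proof.} For $\rho<1$ let $G=(\one-\rho\UM)^{-1}$ and $A=G+G^*-\one=(1-\rho^2)GG^*$. The operators $A$ and $A^{-1}$ are positive and uniformly bounded in the phases. Therefore
$$
K(x,y)\;=\;\EE\,\frac{|A(x,y)|^2}{A(x,x)A(y,y)}
$$
has bounded row sums. It defines a $\Gamma$-invariant bounded operator $K$ with unit diagonal, which is positive by Schur's product theorem. On invariant bounded operators, $\tr(B)=\sum_{x\in F}B(x,x)$ is a positive trace. The kernel $\mu(x,y)=e^{-\frac34d(x,y)}$ is bounded by (A4). Hence
\begin{equation}
\label{eq-trace}
\sum_{x\in F}\sum_y\mu(x,y)K(x,y)\;=\;\tr(K^{\frac12}\mu K^{\frac12})\;\leq\;\|\mu\|\,|F|\;.
\end{equation}

Next we bound $K(x,y)$ from below. Let $s$ be $\rho$ times the scattering matrix of $\{x,y\}$ taken at $\zeta=\rho$, and $\omega={\rm diag}(\omega_x,\omega_y)$. The compression of $G$ to $\{x,y\}$ is $g=(\one-\omega s)^{-1}$, and that of $A$ is $g\,\omega(\one-ss^*)\omega^*g^*$. Denote the rows of $(\one-ss^*)^{\frac12}$ by $b_x,b_y$. By Cramer's rule, the rows of $g\,\omega(\one-ss^*)^{\frac12}$ are non-zero multiples of
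$$
v_x\;=\;b_x+\omega_y(s_{xy}b_y-s_{yy}b_x)\;,\qquad
v_y\;=\;b_y+\omega_x(s_{yx}b_x-s_{xx}b_y)\;.
$$
Thus $K(x,y)=\EE\,|\langle v_x,v_y\rangle|^2\|v_x\|^{-2}\|v_y\|^{-2}$. Fix all phases except $\omega_x,\omega_y$, which fixes $s$, and suppose $\|b_y\|\geq\|b_x\|$. Then $\|v_x\|,\|v_y\|\leq3\|b_y\|$. The mean of $|\langle v_x,v_y\rangle|^2$ over the two phases is at least that of $|\langle v_x,b_y\rangle|^2$, which equals
$$
|\langle b_x,b_y\rangle|^2+|\langle s_{xy}b_y-s_{yy}b_x,b_y\rangle|^2\;\geq\;\tfrac12\,|s_{xy}|^2\,\|b_y\|^4\;.
$$
If $\|b_x\|\geq\|b_y\|$, the same holds with $x$ and $y$ exchanged. Consequently
$$
K(x,y)\;\geq\;\tfrac1{162}\;\EE\min\{|s_{xy}|^2,|s_{yx}|^2\}\;.
$$
As $\rho\uparrow1$, the matrix $s$ tends to a unitary and the expectation tends to $\tau(x,y)$. Fatou's lemma in \eqref{eq-trace} concludes the proof. \hfill$\Box$

\section{The Hall number}

Let $\chi(p_1,p_2,p_3;z)\in\{0,\pm1\}$ be the winding number around $z$ of the geodesic triangle with vertices $p_1,p_2,p_3$. The point $z$ is always taken off the countably many geodesics through two vertices, and is often suppressed. The function $\chi$ is alternating and satisfies
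\begin{equation}
\label{eq-cocycle}
\chi(p_1,p_3,p_4)-\chi(p_2,p_3,p_4)\;=\;\chi(p_1,p_2,p_4)-\chi(p_1,p_2,p_3)\;.
\end{equation}
The quadrilateral with vertices $a^+,x^-,x^+,b^-$ has the winding number
$$
q(a,x,b;z)\;=\;\chi(a^+,x^-,x^+;z)+\chi(a^+,x^+,b^-;z)\;.
$$
By (A1), $\int_\HM dz\,|q|\leq2\pi$, however far apart the vertices are. Set
$$
w^O_x(z)\;=\;\sum_{a,b\in O\setminus\{x\}}\Lambda^O_x(a,b)\;q(a,x,b;z)\;.
$$
Since $\sum_{a,b}\Lambda_x^O(a,b)\leq1$, mass transport gives
\begin{equation}
\label{eq-wbound}
\int_Ddz\sum_{x\in\Ee}\EE\,\bigl|w_x^{O^x_\eta}(z)\bigr|\;\leq\;2\pi|F|\;.
\end{equation}

\begin{defini}
The mean winding $W$, the function $h$ and the Hall number $\sigma$ are
$$
W(z)=\int_0^1\!d\eta\,\sum_{x\in\Ee}\EE\,w_x^{O^x_\eta}(z)\;,\qquad
h=L\,\blk-W\;,\qquad
\sigma(S)=\frac1{|D|}\int_Ddz\;h(z)\;.
$$
\end{defini}

To see what $W$ measures, complete the current of each scattering wave to a closed one by geodesics leading from its exits back to its entrance. The total winding number of these currents around $z$ is
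$$
H^O(z)\;=\;\sum_{a\in O}\;\sum_{f\notin O}J^O(a,f)\;\chi(a^+,f^-,f^+;z)\;.
$$
For all $O\supset O_\eta$, this series is dominated termwise by
\begin{equation}
\label{eq-majorant}
\sum_{a,f\in\Ee}J^{O_\eta^a}(a,f)\,|\chi(a^+,f^-,f^+;z)|\;.
\end{equation}
By \eqref{eq-dwell} and (A1), the expectation of \eqref{eq-majorant} has integral at most $\pi|F|/\eta$ over $D$. So $H^O(z)$ converges absolutely for almost all $z$ and $O_\eta$. It is continuous under monotone limits of sets $O\supset O_\eta$.

\begin{proposi}
\label{prop-winding}
Let $S$ be generic. If $x\in O$ and $O\setminus\{x\}\supset O_\eta$, then
\begin{equation}
\label{eq-Hdiff}
H^{O\setminus\{x\}}(z)-H^O(z)\;=\;w_x^O(z)\;.
\end{equation}
Moreover, $\EE\,H^{O_\eta}\to W$ in $L^1(D)$ as $\eta\downarrow0$.
\end{proposi}

\noindent{\bf Proof.} Let $s=\psi^O(x,x)$, $j(f)=|\psi^O(f,x)|^2$ and $p_a=|\psi^O(x,a)|^2/(1-|s|^2)$ for $a\in O\setminus\{x\}$. By Lemmata~\ref{lem-generic} and \ref{lem-dwell}, $\sum_ap_a=1$ and $j$ is summable. By Lemma~\ref{lem-close}, $\Lambda_x^O(a,f)=\EE\,p_aj(f)$ and $J^{O\setminus\{x\}}(a,x)=\EE\,p_a$. Hence the left hand side of \eqref{eq-Hdiff} is the mean over the phases of
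$$
\sum_ap_a\Bigl[\chi(a^+,x^-,x^+)+\sum_{f\notin O}j(f)\bigl(\chi(a^+,f^-,f^+)-\chi(x^+,f^-,f^+)\bigr)\Bigr]\;.
$$
Apply \eqref{eq-cocycle}, and then \eqref{eq-flux} with $g=\chi(a^+,x^+,\cdot\,)$. The sum over $f$ becomes $\sum_{b\in O}j(b)\chi(a^+,x^+,b^-)$. Its term $b=x$ is $-|s|^2\chi(a^+,x^-,x^+)$. As $1-|s|^2=\sum_{b\in O\setminus\{x\}}j(b)$, the square bracket equals $\sum_{b\in O\setminus\{x\}}j(b)\,q(a,x,b)$. This proves \eqref{eq-Hdiff}.

By \eqref{eq-paths}, $H^O$ is a series with terms $|c_k(a,f)|^2\chi(a^+,f^-,f^+)$. Each is multiplied by the indicator that $a$ is open and that the finite set $\supp\,k\cup\{f\}$ is closed. So $\EE H^{O_\eta}(z)$ is $\eta$ times a power series in $1-\eta$. For almost every $z$ it converges absolutely for all $\eta>0$, by \eqref{eq-majorant}. It can thus be differentiated termwise, which gives Russo's formula
$$
\partial_\eta\,\EE H^{O_\eta}\;=\;\sum_x\EE\bigl(H^{O_\eta\cup\{x\}}-H^{O_\eta\setminus\{x\}}\bigr)\;=\;-\sum_x\EE\,w_x^{O^x_\eta}\;.
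$$
Here \eqref{eq-Hdiff} was used on the event $x\notin O_\eta$, of which the summand is independent. As $H^{O_1}=0$, the claim follows from \eqref{eq-wbound}. \hfill$\Box$

\begin{theo}
\label{theo-Hoelder}
For all $S,S'\in{\rm U}(2L)$,
$$
|\sigma(S)-\sigma(S')|\;\leq\;\frac{400}{\kappa}\;\|S-S'\|^{\frac12}\;.
$$
Furthermore, $\sigma\left(\begin{smallmatrix}\one&0\\0&\one\end{smallmatrix}\right)=0$ and $\sigma\left(\begin{smallmatrix}0&\one\\\one&0\end{smallmatrix}\right)=L$.
\end{theo}

\noindent{\bf Proof.} Let $\epsilon=\|S-S'\|>0$ and $O=O_\eta^x$, and let primes refer to $S'$. Let $u$ and $v$ be the row and the column $x$ of the scattering matrix, without the diagonal entry. By unitarity, $\|u\|^2=\|v\|^2=m\leq1$. Then $\Lambda_x^O$ is the mean of $m\,p\otimes r$, with the probability vectors $p_a=|u_a|^2/m$ and $r_b=|v_b|^2/m$. One has $|m-m'|\leq\|mp-m'p'\|_1\leq2\|u-u'\|$, and therefore $\min\{m,m'\}\|p-p'\|_1\leq4\|u-u'\|$. The same holds for $r$ and $v$. Thus
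$$
\|m\,p\otimes r-m'p'\otimes r'\|_1\;\leq\;6\,\|u-u'\|+4\,\|v-v'\|\;.
$$

For the wave injected through $x$, consider the exit amplitudes $\Psi=(\phi_n(b))_{n\geq0,\,b\in O}$ and the dwell time $\Theta=\sum_n\|\phi_n\|^2$. Let $\Psi_N$ be the exit amplitudes when $S$ is used in the first $N$ steps and $S'$ afterwards, so that $\Psi_0=\Psi'$. By \eqref{eq-loss}, the later exit amplitudes are a contractive linear function of the present state. Hence $\|\Psi_{N+1}-\Psi_N\|\leq\epsilon\|\phi_N\|$ and $\|\Psi-\Psi_N\|\leq2\|\phi_N\|$. As $\|\phi_n\|$ decreases, the choice $N=\lfloor2/\epsilon\rfloor$ gives
$$
\|\Psi-\Psi'\|\;\leq\;\epsilon\sqrt{N\Theta}+2\sqrt{\Theta/(N+1)}\;\leq\;\sqrt{8\epsilon\Theta}\;.
$$
By orthogonality, $\EE\|v-v'\|^2\leq\EE\|\Psi-\Psi'\|^2$. So \eqref{eq-dwell} yields $\sum_{x\in F}\EE\|v-v'\|\leq|F|\sqrt{8\epsilon/\eta}$, and the same holds for $u$ by reversal. Mass transport and $\int dz\,|q|\leq2\pi$ now give
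$$
|\sigma(S)-\sigma(S')|\;\leq\;\frac{2\pi}{|D|}\int_0^1d\eta\;10\,|F|\sqrt{8\epsilon/\eta}\;\leq\;\frac{400}{\kappa}\sqrt\epsilon\;.
$$

For $S=\one$ the channels form $L$ cycles around each black tile. Then $\Lambda_x^O(a,b)$ is $1$ if $a$ and $b$ are the nearest open channels other than $x$ before and after $x$ on its cycle, and $0$ otherwise. Realize all $O_\eta$ by independent uniform marks. As $\eta$ decreases, the channels of a cycle close one after another. Each closing except the last joins two arcs, and adds its quadrilateral to the region between the arcs and their chords. In the end the winding numbers add up to that of the whole cycle. Hence $W=L\,\blk$ and $\sigma=0$. For the second matrix the cycles run clockwise around the white tiles, so $W=-L(1-\blk)$ and $\sigma=L$. \hfill$\Box$

\section{Slits and quantization}

The aim of this section is to identify $\sigma$ with an index in the singular case. Let $\xi$ be a unit tangent vector at $z\in D$, and denote the average over $\xi$ with respect to the Liouville measure by $\langle\,\cdot\,\rangle$. The oriented geodesic $\geo$ through $\xi$ consists of a forward ray $\ell$ and a backward ray $\ell'$. For almost every $\xi$ it contains no vertex. Let $g_R$ be the geodesic flow and $z_R$ the base point of $g_R\xi$.

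The {\it slit} $\Sigma$ is the set of channels crossing $\ell$ beyond $z_R$, and $X$ is the set of the other channels crossing $\geo$. By (A2) there is $R_0$ such that a channel crossing a ray from $z$ beyond the distance $R_0$ has both ends within the angle $\frac\pi{16}$ of that ray, as seen from $z$. We always take $R\geq R_0$.

Set $\cro(p,p')=1$ if the segment from $p$ to $p'$ crosses $\ell$ from right to left, $-1$ if it crosses from left to right, and $0$ otherwise. Write $\cro(f)=\cro(f^-,f^+)$. The winding number of a polygon around $z$ is the sum of $\cro$ over its sides.

Let $\Far(x,z)$ be the set of channels with an end $p$ such that the angle at $z$ between $p$ and $x^+$ is at least $\frac\pi4$. Define
$$
\Phi(x,z)\;=\;\EE\sum_{y\in O_\eta\cap\,\Far(x,z)}\bigl(J^{O_\eta^x}(x,y)+J^{O_\eta^x}(y,x)\bigr)\;.
$$

\begin{lemma}
\label{lem-far}
Uniformly in $\eta$, one has $\bigl\langle\sum_{x\in\Sigma}\Phi(x,z)\bigr\rangle\leq Ce^{-R}$. The same holds for the channels crossing $\ell'$ beyond the distance $R$.
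\end{lemma}

\noindent{\bf Proof.} Given $z$, the fraction of directions for which $x\in\Sigma$ is at most $Ce^{-d(z,x^+)}$ by (A2). It is zero unless $d(z,x^+)\geq R-C$. Use mass transport to sum over $x\in F$ and integrate over $z\in\HM$. For fixed $x$ and $y$, the points $z$ with $y\in\Far(x,z)$ lie within bounded distance of a geodesic segment starting at $x^+$, by (A3). The integral over $z$ is therefore at most $Ce^{-R}$. The remaining sum over $y$ is at most $2$. \hfill$\Box$

\vspace{.2cm}

Let $O\supset\Sigma$, and let $a,b\in O$ be such that $a^+$ and $b^-$ lie on different sides of $\geo$. Then $J^{O\cup X}(a,b)=0$. Closing the channels of $X\setminus O$ one after another, Lemma~\ref{lem-close} gives
\begin{equation}
\label{eq-separate}
J^O(a,b)\;=\;\sum_{x\in X\setminus O}\Lambda_x^{O(x)}(a,b)\;,
\end{equation}
where $O(x)\supset O\cup\{x\}$ is the set of open channels just before $x$ is closed.

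\begin{lemma}
\label{lem-index}
In the singular case,
\begin{equation}
\label{eq-tausum}
\Bigl\langle\;\sum_{x\in X}\sum_{y\in\Sigma}\tau(x,y)\Bigr\rangle\;<\;\infty\;.
\end{equation}
For almost every $\xi$, the series
$$
\ind(\Sigma)\;=\;\sum_{a,b\in\Sigma}J^\Sigma(a,b)\;\cro(a^+,b^-)
$$
is absolutely bounded by the double sum in \eqref{eq-tausum}. Its value is an integer depending only on $g_R\xi$.
\end{lemma}

\noindent{\bf Proof.} If $x\in X$ and $y\in\Sigma$, then $\geo$ meets both channels and $z_R$ lies between the crossing points. By (A2), the set of such $\xi$ in the unit tangent bundle of $\HM$ has measure at most $C(1+d(x,y))e^{-d(x,y)}$. Mass transport and Proposition~\ref{prop-twopoint} give \eqref{eq-tausum}. The bound on the series follows from \eqref{eq-separate} with $O=\Sigma$, from \eqref{eq-marginals} and from monotonicity.

Let $\psi$ be the scattering matrix of $\Sigma$, which is unitary by Theorem~\ref{theo-dichotomy}. Let $P^\pm$ project onto the channels $a\in\Sigma$ with $a^\pm$ to the left of $\geo$. As $R\geq R_0$, a segment between ends of slit channels can cross $\geo$ only on $\ell$. Therefore
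$$
\ind(\Sigma)\;=\;\EE\,\|P^-\psi(\one-P^+)\|_{\rm HS}^2\;-\;\EE\,\|(\one-P^-)\psi P^+\|_{\rm HS}^2\;,
$$
which depends only on $g_R\xi$. For $T=P^-\psi P^+:{\rm Ran}\,P^+\to{\rm Ran}\,P^-$, the two squared norms are $\Tr(\one-TT^*)$ and $\Tr(\one-T^*T)$. They are finite, so $T$ is Fredholm and their difference is minus its index. This is the usual index of a pair of projections \cite{ASS,Kit}. By \eqref{eq-Moebius}, opening finitely many further channels changes $T$ by an operator of finite rank. So the index does not depend on any finite set of phases. By Kolmogorov's zero-one law it is almost surely constant, and $\ind(\Sigma)\in\ZM$. \hfill$\Box$

\vspace{.2cm}

We can thus define an integer-valued function $\nu$ on the unit tangent bundle of $\Gamma\backslash\HM$, not depending on $R$, by
$$
\nu(g_R\xi)\;=\;L\,\blk(z_R)+\ind(\Sigma)\;.
$$

\begin{theo}
\label{theo-quant}
Let $S$ be generic and suppose that $\UM$ almost surely has singular spectrum. Then $\nu$ is almost everywhere equal to the constant $\sigma(S)$. In particular, $\sigma(S)\in\ZM$.
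\end{theo}

\noindent{\bf Proof.} Let $O=O_\eta\cup\Sigma$. We first show that opening the slit hardly changes the winding around $z$, and then evaluate the winding in presence of the slit.

\vspace{.1cm}

{\it Step 1.} Open the channels $x\in\Sigma\setminus O_\eta$ one after another, and apply \eqref{eq-Hdiff} each time. If neither $a$ nor $b$ is in $\Far(x,z)$, then the quadrilateral lies in a convex sector with apex $z$, and $q(a,x,b;z)=0$. No channel of $\Sigma$ is in $\Far(x,z)$. So only pairs with $a$ or $b$ in $O_\eta\cap\Far(x,z)$ contribute. By $|q|\leq2$, \eqref{eq-marginals} and monotonicity, the mean modulus of the change due to $x$ is at most $2\Phi(x,z)$. Lemma~\ref{lem-far} gives, uniformly in $\eta$,
\begin{equation}
\label{eq-step1}
\bigl\langle\,\EE\,|H^{O_\eta}(z)-H^O(z)|\,\bigr\rangle\;\leq\;Ce^{-R}\;.
\end{equation}

{\it Step 2.} Write $\chi(a^+,f^-,f^+)=\cro(f)+\cro(a^+,f^-)-\cro(a^+,f^+)$ and use \eqref{eq-flux} with $g=\cro(a^+,\cdot\,)$. Only finitely many closed channels cross $\ell$, and each has $\sum_{a\in O}J^O(a,f)=1$ by Lemma~\ref{lem-dwell}. Hence
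\begin{equation}
\label{eq-step2}
H^O(z)\;=\;\sum_{f\notin O}\cro(f)\;-\;\sum_{a,b\in O}J^O(a,b)\;\cro(a^+,b^-)\;.
\end{equation}
The estimates below show that the double sum converges absolutely. We determine the limit of the mean of \eqref{eq-step2} as $\eta\downarrow0$, in $L^1$ with respect to $\xi$.

Black tiles lie to the left of the channels. So the mean of the first sum is
$$
(1-\eta)\,L\,\bigl(\blk(z)-\blk(z_R)\bigr)\;.
$$
For $a,b\in\Sigma$, \eqref{eq-paths} shows that $J^O(a,b)\leq J^\Sigma(a,b)$ and $\EE J^O(a,b)\to J^\Sigma(a,b)$. By Lemma~\ref{lem-index} and dominated convergence, these pairs contribute $\ind(\Sigma)$ to the double sum in the limit.

In every other pair, $a$ or $b$ belongs to $O_\eta$. Expand these terms by \eqref{eq-separate}, and fix $R'>R$. A channel $x\in X$ crossing $\geo$ within the distance $R'$ of $z$ contributes in modulus at most
$$
\sum_{y\in O_\eta\setminus\{x\}}\bigl(J^{O_\eta^x}(x,y)+J^{O_\eta^x}(y,x)\bigr)\;\leq\;2\,\bigl(1-J^{O_\eta^x}(x,x)\bigr)\;.
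$$
The mean of this tends to $2(1-\EE|s_x|^2)=0$. The number of such channels is bounded in terms of $R'$.

The remaining channels of $X$ form a set $X'$, and they cross $\ell'$ beyond the distance $R'$. If the segment from $a^+$ to $b^-$ crosses $\ell$, then one of its ends makes an angle of at least $\frac\pi2$ with $\ell'$. Thus $a$ or $b$ lies in $\Far(x,z)$ for $x\in X'$. That channel is in $O_\eta$ or in $\Sigma$. By \eqref{eq-marginals} and monotonicity, the mean absolute contribution of $X'$ is at most
$$
\sum_{x\in X'}\Bigl(\Phi(x,z)+2\sum_{y\in\Sigma}\tau(x,y)\Bigr)\;.
$$
By Lemma~\ref{lem-far} and \eqref{eq-tausum}, the average of this tends to $0$ as $R'\to\infty$, uniformly in $\eta$. Altogether,
\begin{equation}
\label{eq-limit}
\lim_{\eta\downarrow0}\;\EE H^O(z)\;=\;L\,\blk(z)-\nu(g_R\xi)\;.
\end{equation}

{\it Step 3.} Regard $h$ as a function of $\xi$. Proposition~\ref{prop-winding}, \eqref{eq-step1} and \eqref{eq-limit} give
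$$
\bigl\langle\,|h-\nu\circ g_R|\,\bigr\rangle\;\leq\;Ce^{-R}\;,\qquad R\geq R_0\;.
$$
The flow preserves the Liouville measure. Comparing both $h$ and $h\circ g_u$ with $\nu\circ g_{R+u}$ therefore gives $\langle|h-h\circ g_u|\rangle\leq2Ce^{-R}$ for all $u\geq0$ and $R\geq R_0$. So $h$ is invariant under the flow, and by (A5) it is equal to its mean $\sigma(S)$. Then $\langle|\sigma(S)-\nu|\rangle\leq Ce^{-R}$ for all $R$, which proves the claim. \hfill$\Box$

\section{The metallic phase}

\begin{theo}
\label{theo-metal}
The following holds on every periodic chessboard in $\HM$ and for every $L\geq1$.

\vspace{.1cm}

\noindent{\rm (i)} If $S$ is generic and $\sigma(S)\notin\ZM$, then almost surely the spectrum of $\UM$ is purely absolutely continuous and equal to the unit circle. Such matrices form a non-empty open subset of ${\rm U}(2L)$.

\vspace{.1cm}

\noindent{\rm (ii)} One has $\sigma(S)=0$ if $\|\beta\|<\epsilon_0$, and $\sigma(S)=L$ if $\|\alpha\|<\epsilon_0$. In both regions the spectrum is almost surely pure point.

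\vspace{.1cm}

\noindent{\rm (iii)} Every continuous path of generic matrices from the first region to the second contains $L$ disjoint open intervals on which {\rm (i)} applies.
\end{theo}

\noindent{\bf Proof.} The first claim of (i) combines Theorems~\ref{theo-dichotomy} and \ref{theo-quant}. The generic matrices are open and dense in the connected group ${\rm U}(2L)$. By Theorem~\ref{theo-Hoelder}, $\sigma$ is continuous and takes the values $0$ and $L$. This gives the second claim.

By Proposition~\ref{prop-loc} and Theorem~\ref{theo-quant}, $\sigma$ is integer-valued on a dense subset of $\{\|\beta\|<\epsilon_0\}$, hence on all of it. This region is connected by the cosine-sine decomposition, and it contains the identity. So $\sigma=0$ there. The other region is treated in the same way, and (ii) follows.

Along a path as in (iii), $\sigma$ takes each of the values $\frac12,\frac32,\ldots,L-\frac12$. Continuity concludes the proof. \hfill$\Box$

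\vspace{.2cm}

The model of Chalker and Coddington has $L=1$ and
$$
S_\vartheta\;=\;\begin{pmatrix}\cos\vartheta&-\sin\vartheta\\ \sin\vartheta&\cos\vartheta\end{pmatrix}\;,\qquad\vartheta\in[0,\tfrac\pi2]\;.
$$

\begin{coro}
\label{coro-scalar}
On every periodic chessboard in $\HM$ there is $\vartheta_0\in(0,\frac\pi2)$ such that the spectrum is almost surely purely absolutely continuous whenever
$$
|\vartheta-\vartheta_0|\;<\;\Bigl(\frac{\kappa}{800}\Bigr)^2\;.
$$
On the regular chessboards $\{p,4\}$, $p\geq5$, one can take the self-dual point $\vartheta_0=\frac\pi4$.
\end{coro}

\noindent{\bf Proof.} Choose $\vartheta_0$ with $\sigma(S_{\vartheta_0})=\frac12$. By Theorem~\ref{theo-Hoelder}, $0<\sigma(S_\vartheta)<1$ on the stated interval. It therefore contains neither $0$ nor $\frac\pi2$, so $S_\vartheta$ is generic on it and Theorem~\ref{theo-metal}(i) applies.

For $L=1$, the quantities $\Lambda_x^O$ depend only on the moduli of the entries of the scattering matrices, because their phases can be absorbed into $\DM$. On $\{p,4\}$, let $\iota$ be the reflection in the geodesic containing an edge. It preserves the oriented network, exchanges the colours and the left and right turns, and reverses winding numbers. Hence $W_{\frac\pi2-\vartheta}\circ\iota=-W_\vartheta$, and $h_{\frac\pi2-\vartheta}\circ\iota=1-h_\vartheta$. These functions are invariant under all symmetries preserving orientation and colours, a group which $\iota$ normalizes. Taking means gives $\sigma(S_{\pi/4})=\frac12$. \hfill$\Box$

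\vspace{.2cm}

\noindent{\bf Remark} Curvature is used twice. The bounded area of triangles makes $\sigma$ continuous, and the exponential decay of visual angles makes the index of a slit well-defined for any singular spectrum. Both properties fail in the Euclidean plane. Accordingly, the lower bound on the width of the metallic window vanishes as $\kappa\to0$. \hfill$\diamond$

\section*{Appendix A: Hyperbolic geometry}

The following standard facts are used in the text.

\begin{itemize}

\item[(A1)] A geodesic triangle has area less than $\pi$, by the Gauss-Bonnet formula.

\item[(A2)] An edge at distance $d$ from a point is seen from it under an angle of at most $Ce^{-d}$. Integrating along a second edge shows that the geodesics meeting two edges at distance $d$ have invariant measure at most $Ce^{-d}$. The Liouville measure is the product of this invariant measure and arc length.

\item[(A3)] If a geodesic segment is seen from $z$ under an angle of at least $\frac\pi4$, then $z$ is within a universally bounded distance of the segment.

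\item[(A4)] The kernel $e^{-\frac34d(x,y)}$ defines a bounded operator on $\ell^2(\Ee)$. Indeed, in the upper half-plane model the mean of $(\Im m\,p')^{\frac12}$ over the circle of radius $d$ around $p$ is at most $C(1+d)e^{-d/2}(\Im m\,p)^{\frac12}$, and this circle has length at most $\pi e^d$. Thus Schur's test applies with the function $x\mapsto(\Im m\,x^+)^{\frac12}$. Sums can be compared with integrals because the number of channels in a unit disc is bounded.

\item[(A5)] The geodesic flow of a compact hyperbolic surface preserves the Liouville measure and is ergodic, by the theorem of Hedlund and Hopf.

\end{itemize}

\begin{thebibliography}{NRLBR}

\bibitem[AM]{AM} M.~Aizenman, S.~Molchanov, {\sl Localization at large disorder and at extreme energies: an elementary derivation}, Commun. Math. Phys. {\bf 157}, 245-278 (1993).

\bibitem[AW]{AW} M.~Aizenman, S.~Warzel, {\sl Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. {\bf 15}, 1167-1222 (2013).

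\bibitem[ABJ1]{ABJ1} J.~Asch, O.~Bourget, A.~Joye, {\sl Localization properties of the Chalker-Coddington model}, arXiv:1001.3625.

\bibitem[ABJ2]{ABJ2} J.~Asch, O.~Bourget, A.~Joye, {\sl Dynamical localization of the Chalker-Coddington model far from transition}, arXiv:1112.4093.

\bibitem[ABJ3]{ABJ3} J.~Asch, O.~Bourget, A.~Joye, {\sl Chirality induced interface currents in the Chalker Coddington model}, arXiv:1708.02120.

\bibitem[ASS]{ASS} J.~Avron, R.~Seiler, B.~Simon, {\sl The index of a pair of projections}, J. Funct. Anal. {\bf 120}, 220-237 (1994).

\bibitem[BO]{BO} S.~Becker, I.~Oltman, {\sl Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum}, arXiv:2609.20798.

\bibitem[BES]{BES} J.~Bellissard, A.~van Elst, H.~Schulz-Baldes, {\sl The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. {\bf 35}, 5373-5451 (1994).

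\bibitem[BS]{BS} I.~Benjamini, O.~Schramm, {\sl Percolation in the hyperbolic plane}, J. Amer. Math. Soc. {\bf 14}, 487-507 (2001).

\bibitem[BM]{BM} H.~Boumaza, L.~Marin, {\sl Absence of absolutely continuous spectrum for random scattering zippers}, arXiv:1303.3116.

\bibitem[Bue]{Bue} M.~B\"uttiker, {\sl Role of quantum coherence in series resistors}, Phys. Rev. B {\bf 33}, 3020-3026 (1986).

\bibitem[CHMM]{CHMM} A.~Carey, K.~Hannabuss, V.~Mathai, P.~McCann, {\sl Quantum Hall effect on the hyperbolic plane}, Commun. Math. Phys. {\bf 190}, 629-673 (1998).

\bibitem[CC]{CC} J.~Chalker, P.~Coddington, {\sl Percolation, quantum tunnelling and the integer Hall effect}, J. Phys. C {\bf 21}, 2665-2679 (1988).

\bibitem[Com]{Com} M.~Combescure, {\sl Spectral properties of a periodically kicked quantum Hamiltonian}, J. Stat. Phys. {\bf 59}, 679-690 (1990).

\bibitem[GKS]{GKS} F.~Germinet, A.~Klein, J.~Schenker, {\sl Dynamical delocalization in random Landau Hamiltonians}, Ann. of Math. {\bf 166}, 215-244 (2007).

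\bibitem[Hal]{Hal} B.~Halperin, {\sl Quantized Hall conductance, current-carrying edge states, and the existence of extended states in a two-dimensional disordered potential}, Phys. Rev. B {\bf 25}, 2185-2190 (1982).

\bibitem[HJ]{HJ} E.~Hamza, A.~Joye, {\sl Spectral transition for random quantum walks on trees}, Commun. Math. Phys. {\bf 326}, 415-439 (2014).

\bibitem[KB]{KB} A.~Khouildi, H.~Boumaza, {\sl Dynamical localization for random scattering zippers}, arXiv:2407.19158.

\bibitem[Kit]{Kit} A.~Kitaev, {\sl Anyons in an exactly solved model and beyond}, Ann. Phys. {\bf 321}, 2-111 (2006), Appendix~C.

\bibitem[Kle]{Kle} A.~Klein, {\sl Extended states in the Anderson model on the Bethe lattice}, Adv. Math. {\bf 133}, 163-184 (1998).

\bibitem[Koz]{Koz} G.~Kozma, {\sl Percolation on a product of two trees}, Ann. Probab. {\bf 39}, 1864-1895 (2011).

\bibitem[MS]{MS} L.~Marin, H.~Schulz-Baldes, {\sl Scattering zippers and their spectral theory}, arXiv:1112.4959.

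\bibitem[NRLBR]{NRLBR} F.~Nathan, M.~Rudner, N.~Lindner, E.~Berg, G.~Refael, {\sl Quantized magnetization density in periodically driven systems}, Phys. Rev. Lett. {\bf 119}, 186801 (2017).

\bibitem[OA1]{OA1} OpenAI, {\sl Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, github.com/openai/math (2026).

\bibitem[OA2]{OA2} OpenAI, {\sl Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint, github.com/openai/math (2026).

\bibitem[SW]{SW} B.~Simon, T.~Wolff, {\sl Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Commun. Pure Appl. Math. {\bf 39}, 75-90 (1986).

\end{thebibliography}

\end{document}
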